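# Products of linear forms and small ideals: Odlyzko's constants hold for every lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a lattice of covolume one in $\mathbb R^{r_1}\times\mathbb C^{r_2}$, and put $n=r_1+2r_2$. We prove that it has a nonzero point at which the norm form is at most $(4\pi e^{1+\gamma})^{-r_1/2}(4\pi e^{\gamma})^{-r_2}e^{o(n)}$. The constants $60.83\ldots$ and $22.38\ldots$ are those of Odlyzko's unconditional discriminant bound, which concerns rings of integers. The theorem improves, by a factor exponential in $n$, the bounds of Rogers and Mulholland for products of linear forms and the bound of Zimmert for the least norm of an ideal in a prescribed class. We also prove that the Poisson summation criterion behind the result cannot give larger constants.

## 1. Introduction

Let $E=\mathbb R^{r_1}\times\mathbb C^{r_2}$, $r=r_1+r_2$ and $n=r_1+2r_2$. Put $d_i=1$ for a real coordinate and $d_i=2$ for a complex one. Define
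$$
|x|^2=\sum_{i=1}^r d_i|x_i|^2,\qquad N(x)=\prod_{i=1}^r|x_i|^{d_i}.
$$
Volumes and dual lattices refer to the Euclidean norm $|\cdot|$. For a lattice $\Lambda\subset E$ let $m(\Lambda)=\inf\{N(x):x\in\Lambda\setminus\{0\}\}$. We study
$$
\mathfrak m(r_1,r_2)=\sup_\Lambda\frac{m(\Lambda)}{\operatorname{covol}(\Lambda)} .
$$
When $r_2=0$, this is the best constant in Minkowski's theorem on the product of $n$ real homogeneous linear forms.

Upper bounds for $\mathfrak m$ have two classical uses in a number field of signature $(r_1,r_2)$ and discriminant $D$. The ring of integers gives $|D|^{1/2}\ge 1/\mathfrak m$. The other ideal lattices show that every ideal class contains an integral ideal of norm at most $\mathfrak m|D|^{1/2}$. Since the 1970s, analytic methods have given better constants for the first statement than are known for the second. We remove this gap, for all lattices at once.

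### 1.1 Literature review

The known results have the asymptotic form
$$
m(\Lambda)\le b_1^{-r_1/2}\,b_2^{-r_2}\,e^{o(n)}\operatorname{covol}(\Lambda).
$$
Their constants, truncated, are as follows.

| Source | Lattices covered | $b_1$ | $b_2$ |
|---|---|---|---|
| Minkowski | all | 7.3 | 5.8 |
| Rogers (1950), Mulholland (1960) | all | 32.5 | 15.7 |
| Zimmert (1981) | ideal lattices | 50.7 | 19.9 |
| Odlyzko (1977), Poitou (1977) | rings of integers | 60.8 | 22.3 |
| Theorem 2.1 | all | 60.8 | 22.3 |

Rogers and Mulholland refined a geometric method of Blichfeldt (1939). The bounds in the fourth row use the Euler product of the Dedekind zeta function, which is not available for a single ideal class. Odlyzko (1990) surveys both kinds of estimate.

Zimmert's bound was improved in small degrees by de la Maza (2002). More is known if one may choose between a class and its twin with respect to the different; see Zimmert (1981) and Oesterlé (1985). Those results do not control a prescribed class. To our knowledge, the second and third rows have remained the best asymptotic bounds for their respective problems.

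### 1.2 Review of Zimmert (1981)

Zimmert applies a test function to the functional equation of a partial zeta function. The terms from the dual side must have a fixed sign. The terms from the original side must have the opposite sign once the norm is large. A term of small norm then has to exist.

This is the same mechanism as in the linear programming bound of Cohn and Elkies (2003) for sphere packings. Zimmert builds his test function from quotients of gamma functions, for which the required positivity holds exactly.

### 1.3 Approach

There are two obstacles.

1. A general lattice has no unit group. We replace Hecke's integration over units by an invariant probability measure on the closure of the diagonal orbit of the lattice.
2. Better test functions are needed. We multiply the gamma factor by a function symmetric under $s\mapsto1-s$ that cancels almost all of its decay on the line $\operatorname{Re}s=1$. The required signs then follow, for large $n$, from a saddle point estimate that is uniform over the whole real axis.

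The idea of deforming a gamma factor by a signed symmetric multiplier, and of proving a matching obstruction by a maximum principle in a strip, is taken from the determination of the Cohn–Elkies exponent for sphere packing by OpenAI (2026). That exponent had been conjectured by Afkhami-Jeddi et al. (2020). We use none of the statements of these papers. In our setting the gamma factor has a pole of order $r$ at the origin. Together with a singularity inserted just to the right of $1$, it provides a real saddle point for every value of the norm.

### 1.4 A toy problem

This subsection is motivation only. Let $K$ be the positive function whose Laplace transform $\int e^{su}K(u)\,du$ is the gamma factor $e^{ng(s)}$ defined below. For large $n$, it decays like $e^{-\sigma u}$ near the point $u=ng'(\sigma)$. Multiplying the transform by $1-s$ therefore produces a function that changes sign near $u=ng'(1)$.

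This choice leads to $(b_1,b_2)=(4\pi e^\gamma,2\pi e^\gamma)$. The symmetric multiplier moves the sign change to the left, and so supplies the missing factors $e$ and $2$.

### 1.5 Outline

Section 2 states the results and Section 3 gives two applications. The Poisson summation criterion is proved in Section 4. The test functions are constructed in Section 5, and Section 6 shows that they are asymptotically optimal. Section 7 discusses what remains open. Facts about the gamma factor are collected in the Appendix.

### 1.6 Frequently used notation

Euler's constant is $\gamma$, and $s=\sigma+it$. The letter $C$ and all implied constants are absolute, unless a subscript indicates otherwise. Set
$$
B=(4\pi e^{1+\gamma})^{r_1/2}(4\pi e^{\gamma})^{r_2}.
$$
Let $k_i(v)=\exp(-\pi d_ie^{2v/d_i})$ and $K=k_1*\cdots*k_r$. For $\sigma>0$, each $e^{\sigma v}k_i(v)$ is continuous, bounded and integrable. Hence so is $e^{\sigma v}K(v)$, and
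$$
G(s):=\int_{\mathbb R}e^{sv}K(v)\,dv=\Big(\tfrac12\pi^{-s/2}\Gamma(s/2)\Big)^{r_1}\Big((2\pi)^{-s}\Gamma(s)\Big)^{r_2}.
$$
We write $G=e^{ng}$, with $g$ holomorphic for $\sigma>0$ and real on the positive axis. Finally,
$$
\nu(\tau)=\frac1{n\tau}\Big(\frac{r_1}{1-e^{-2\tau}}+\frac{r_2}{1-e^{-\tau}}\Big),\qquad \tau>0 .
$$

## 2. Main results

**Theorem 2.1.** For every signature,
$$
\mathfrak m(r_1,r_2)\le B^{-1}\exp\big(Cn^{15/16}\big).
$$

Since a ring of integers has $m=1$, larger constants in this theorem would also improve Odlyzko's unconditional discriminant bound.

### 2.1 A criterion from Poisson summation

Let $W:\mathbb R\to\mathbb R$ be measurable with $\int(1+e^{-y})|W(y)|\,dy<\infty$. Define
$$
H(s)=\int e^{-sy}W(y)\,dy,
$$
$$
F(u)=\int K(u+y)W(y)\,dy,\qquad F^*(u)=\int K(u-y)e^{-y}W(y)\,dy .
$$
The function $H$ is bounded and continuous for $0\le\sigma\le1$, and holomorphic inside this strip. The functions $F$ and $F^*$ are continuous. For $0<\sigma\le1$, Fubini's theorem gives the absolutely convergent transforms
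$$
\int e^{su}F(u)\,du=G(s)H(s),\qquad \int e^{su}F^*(u)\,du=G(s)H(1-s). \tag{1}
$$

**Definition 2.2.** We call $W$ a *test function with threshold* $u_0\in\mathbb R$ if
$$
H(1)>H(0),\qquad F^*\ge0\ \text{ on }\mathbb R,\qquad F\le0\ \text{ on }(u_0,\infty).
$$

**Proposition 2.3.** If a test function with threshold $u_0$ exists, then $\mathfrak m(r_1,r_2)\le e^{u_0}$.

### 2.2 The best threshold

**Proposition 2.4.** For all sufficiently large $n$ and every signature of degree $n$, there is a test function with threshold
$$
u_0\le-\log B+Cn^{15/16}.
$$

**Theorem 2.5.** For all sufficiently large $n$ and every signature of degree $n$, every test function has threshold
$$
u_0\ge-\log B-C\sqrt{n\log n}.
$$

Thus Odlyzko's constants are exactly the asymptotic limit of the criterion.

## 3. Applications

We use Mahler's compactness criterion here and in Section 4 (see Cassels, 1959). It says that a set of lattices of covolume one is relatively compact if and only if their nonzero vectors have lengths bounded away from zero. We combine it with the inequality between arithmetic and geometric means,
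$$
|x|^2\ge nN(x)^{2/n}. \tag{2}
$$

**Corollary 3.1 (ideal classes).** In a number field of signature $(r_1,r_2)$ and discriminant $D$, every ideal class contains an integral ideal of norm at most
$$
(4\pi e^{1+\gamma})^{-r_1/2}(4\pi e^\gamma)^{-r_2}\exp\big(Cn^{15/16}\big)\,|D|^{1/2}.
$$

*Proof.* Take a fractional ideal $\mathfrak b$ in the inverse class. Its image in $E$ has covolume $N(\mathfrak b)|D|^{1/2}$. The norms of its nonzero elements are positive integer multiples of $N(\mathfrak b)$, so the minimum is attained at some $x$. The ideal $x\mathfrak b^{-1}$ is integral, lies in the given class and has norm $N(x)/N(\mathfrak b)$. Apply Theorem 2.1. ∎

**Corollary 3.2 (multiplicative approximation).** Let $\|\cdot\|$ denote the distance to the nearest integer. For $n\ge2$ and all real $\alpha_1,\dots,\alpha_{n-1}$,
$$
\liminf_{q\to\infty}\;q\,\|q\alpha_1\|\cdots\|q\alpha_{n-1}\|\le(4\pi e^{1+\gamma})^{-n/2}\exp\big(Cn^{15/16}\big).
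$$

*Proof.* We follow the reduction of Cassels and Swinnerton-Dyer (1955). Let $\theta>0$ be smaller than the lower limit. Then each $\alpha_i$ is irrational. Consider the lattice $\Lambda$ of points
$$
(q,\,q\alpha_1-p_1,\dots,q\alpha_{n-1}-p_{n-1}),\qquad q,p_i\in\mathbb Z,
$$
which has covolume one.

For some $q_0$, the points with $|q|\ge q_0$ satisfy $N\ge\theta$. Every other nonzero point has one of its last $n-1$ coordinates bounded away from zero, uniformly. Under $t_k=\operatorname{diag}(e^{-(n-1)k},e^k,\dots,e^k)$, these other points tend to infinity uniformly as $k\to\infty$, while $N$ is preserved.

By (2) and Mahler's criterion, $t_k\Lambda$ has a limit point $L$, and $m(L)\ge\theta$. Hence $\theta\le\mathfrak m(n,0)$. ∎

The base of the exponential here is $7.79\ldots$, against $5.70\ldots$ from Rogers's theorem.

## 4. Proof of Proposition 2.3

Suppose that $\Lambda$ has covolume one and $m(\Lambda)>e^{u_0}$. We derive a contradiction.

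### 4.1 An invariant measure

Let $T$ be the group of maps $x\mapsto(t_1x_1,\dots,t_rx_r)$ with $t_i>0$ and $\prod t_i^{d_i}=1$. It preserves $N$ and volume. By (2) and Mahler's criterion, the closure $\mathcal X$ of the orbit $T\Lambda$ is compact. By continuity of $N$, every $L\in\mathcal X$ satisfies $m(L)\ge m(\Lambda)$.

Duality is continuous and $(tL)^*=t^{-1}L^*$. The dual lattices therefore also form a compact $T$-invariant set. A nonzero vector with a vanishing coordinate can be made arbitrarily short by $T$. So no such vector belongs to $L$ or $L^*$ for $L\in\mathcal X$.

By the Markov–Kakutani theorem, a continuous action of an abelian group on a compact metric space preserves a probability measure. Fix one on $\mathcal X$, and write $\mathbb E$ for its expectation. Put
$$
\Theta(y)=\mathbb E\sum_{x\in L}\exp\big(-\pi e^{2y/n}|x|^2\big),
$$
and define $\Theta^*$ in the same way with $L^*$. Both are finite by compactness, and both are decreasing. Poisson summation gives
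$$
\Theta(y)=e^{-y}\,\Theta^*(-y). \tag{3}
$$
In particular,
$$
\Theta(y)\le\Theta(0)+e^{-y}\Theta^*(0). \tag{4}
$$

### 4.2 Unfolding

**Lemma 4.1.** There are positive Radon measures $\mu$ and $\mu^*$ on $\mathbb R$, with $\mu$ supported in $[\log m(\Lambda),\infty)$, such that
$$
\Theta(y)=1+\int K(u+y)\,\mu(du),\qquad \Theta^*(y)=1+\int K(u+y)\,\mu^*(du).
$$

*Proof.* For $x\in L\setminus\{0\}$ put $v(x)=(d_i\log|x_i|)_{i\le r}$. Define a measure on $\mathbb R^r$ by
$$
\rho(S)=\mathbb E\,\#\{x\in L\setminus\{0\}:v(x)\in S\}.
$$
It is locally finite because $\mathcal X$ is compact. The $T$-invariance of $\mathbb E$ makes it invariant under translation by the hyperplane $\sum v_i=0$.

Use the coordinates $v_1,\dots,v_{r-1}$ and $u=\sum_{i\le r}v_i$. By uniqueness of Haar measure,
$$
\rho=dv_1\cdots dv_{r-1}\,\mu(du)
$$
for a Radon measure $\mu$. Since $u=\log N(x)$, this measure has the stated support.

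Now
$$
\exp\big(-\pi e^{2y/n}|x|^2\big)=\prod_{i=1}^r k_i\big(v_i+d_iy/n\big).
$$
Because $\sum d_i=n$, integrating over $v_1,\dots,v_{r-1}$ at fixed $u$ gives $K(u+y)$. The term $1$ comes from $x=0$. The argument for $L^*$ is the same. ∎

### 4.3 Conclusion

Multiply (3) by $W(y)$ and integrate. By (4) and Lemma 4.1, all integrals converge absolutely, and
$$
H(0)+\int F\,d\mu=H(1)+\int F^*\,d\mu^* .
$$
The first integral is at most zero, because $\mu$ is supported in $(u_0,\infty)$. The second is at least zero. Hence $H(0)\ge H(1)$, contrary to Definition 2.2. ∎

## 5. Proofs of Proposition 2.4 and Theorem 2.1

### 5.1 The multiplier

Fix $0<\delta\le\frac12$ and set
$$
\varepsilon=\delta^2/4,\qquad a=1+\varepsilon,\qquad \beta=\delta\varepsilon,\qquad c=\beta/2=\delta^3/8 .
$$
Define
$$
h(s)=-(1-\delta)\int_\delta^{1/\delta}\frac{\cosh\big((s-\frac12)\tau\big)}{\cosh(\tau/2)}\,e^{-\tau}\nu(\tau)\,d\tau,
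$$
$$
p(s)=-\beta\log(a-s)-\beta\log(s+\varepsilon),
$$
with principal branches.

The function $h$ is entire and bounded on vertical strips. The function $p$ is holomorphic for $-\varepsilon<\sigma<a$. Both are invariant under $s\mapsto1-s$. On $0<\sigma<a$ put
$$
\psi=g+h+p,\qquad \lambda=\lambda(\sigma)=\min(\sigma,a-\sigma)<1 .
$$

**Lemma 5.1.** For $0<\sigma<a$ and real $t$,
$$
\operatorname{Re}\psi(\sigma+it)-\psi(\sigma)\le-c\log(1+t^2/\lambda^2), \tag{5}
$$
$$
2c\le\lambda^2\psi''(\sigma)\le C,\qquad|\psi'''(\sigma+it)|\le C\lambda^{-3}. \tag{6}
$$
Moreover, $\psi'$ is an increasing bijection from $(0,a)$ to $\mathbb R$.

*Proof.* We first show that, for $\delta\le\tau\le1/\delta$,
$$
(1-\delta)\frac{\cosh\big((\sigma-\frac12)\tau\big)}{\cosh(\tau/2)}\,e^{-\tau}\le(1-\delta/4)\,e^{-\sigma\tau}. \tag{7}
$$
If $\sigma\le1$, the quotient of hyperbolic cosines is at most one and $e^{-\tau}\le e^{-\sigma\tau}$. If $1<\sigma<a$, the quotient is at most $e^{(\sigma-1)\tau}$. The left side is then at most
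$$
(1-\delta)e^{2\varepsilon/\delta}e^{-\sigma\tau}\le e^{-\delta/2}e^{-\sigma\tau}.
$$
This proves (7).

Next,
$$
\operatorname{Re}h(\sigma+it)-h(\sigma)=(1-\delta)\int_\delta^{1/\delta}(1-\cos t\tau)\frac{\cosh\big((\sigma-\frac12)\tau\big)}{\cosh(\tau/2)}e^{-\tau}\nu(\tau)\,d\tau .
$$
By (7) and Lemma A.1(a), this cancels at most a fraction $1-\delta/4$ of the decrease of $\operatorname{Re}g$. Therefore
$$
\operatorname{Re}(g+h)(\sigma+it)-(g+h)(\sigma)\le-\frac\delta{16}\log(1+t^2/\sigma^2).
$$
Also,
$$
\operatorname{Re}p(\sigma+it)-p(\sigma)\le-\frac\beta2\log\big(1+t^2/(a-\sigma)^2\big).
$$
Since $c=\beta/2\le\delta/16$, adding these inequalities gives (5). Letting $t\to0$ in (5) gives the lower bound in (6).

For $k=2,3$, use $|\cosh z|,|\sinh z|\le\cosh(\operatorname{Re}z)$, together with (7) and Lemma A.1(b). They show that both $|g^{(k)}(s)|$ and $|h^{(k)}(s)|$ are at most
$$
\int_0^\infty\tau^ke^{-\sigma\tau}\nu(\tau)\,d\tau\le C\sigma^{-k}.
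$$
Directly, $|p^{(k)}(s)|\le C\lambda^{-k}$. This proves the upper bounds in (6).

Finally, $g'(\sigma)\to-\infty$ as $\sigma\downarrow0$, and $p'(\sigma)\to+\infty$ as $\sigma\uparrow a$. In each limit the other two derivatives stay bounded. ∎

### 5.2 A uniform saddle point estimate

Let $P$ be a real linear polynomial with $|P'|=1$ and $|P|\le2$ on $(0,a)$. If $cn\ge3$, define
$$
I_P(u)=\frac1{2\pi i}\int_{\sigma-i\infty}^{\sigma+i\infty}P(s)\,e^{n\psi(s)-su}\,ds,\qquad u\in\mathbb R .
$$
By (5) and Cauchy's theorem, the integral converges absolutely and does not depend on $\sigma\in(0,a)$. It is real by conjugate symmetry.

**Lemma 5.2.** There is an absolute constant $C_1$ with the following property. If $n\ge C_1\delta^{-16}$, $\sigma\in(0,a)$ and $|P(\sigma)|\ge\varepsilon/4$, then $I_P(n\psi'(\sigma))$ is nonzero and has the sign of $P(\sigma)$.

*Proof.* Take $C_1\ge24$, so that $cn\ge3$. Integrate on the line through $\sigma$, and substitute $t=\lambda v/\sqrt n$. Up to a positive factor, $I_P(n\psi'(\sigma))$ equals
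$$
\int_{\mathbb R}P(\sigma+it)\,e^{z(v)}\,dv,\qquad z(v)=n\big[\psi(\sigma+it)-\psi(\sigma)-it\psi'(\sigma)\big].
$$
Put $\kappa=\lambda^2\psi''(\sigma)\in[2c,C]$. Taylor's theorem and (6) give, for every real $v$,
$$
|z(v)+\kappa v^2/2|\le C|v|^3n^{-1/2}.
$$
By (5) and Bernoulli's inequality,
$$
|e^{z(v)}|\le(1+v^2/n)^{-cn}\le(1+cv^2/3)^{-3}.
$$
The last expression also bounds $e^{-\kappa v^2/2}$. We now use
$$
|e^{z_1}-e^{z_2}|\le|z_1-z_2|\max(|e^{z_1}|,|e^{z_2}|),\qquad |P(\sigma+it)-P(\sigma)|\le|v|n^{-1/2}.
$$
They yield
$$
\Big|\int P(\sigma+it)e^{z(v)}dv-P(\sigma)\sqrt{2\pi/\kappa}\,\Big|
\le\frac C{\sqrt n}\int\frac{|v|+|v|^3}{(1+cv^2/3)^3}\,dv\le\frac{C}{c^2\sqrt n}.
$$
The error is at most $C\delta^2/\sqrt{C_1}$. The main term has absolute value at least $\delta^2/C$. A sufficiently large $C_1$ proves the lemma. ∎

### 5.3 Proof of Proposition 2.4

Take $\delta=(C_1/n)^{1/16}$, with $n$ large enough that $\delta\le\frac12$. Set
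$$
R(s)=1+\varepsilon/4-s,\qquad A=8/\varepsilon,\qquad H(s)=A^sR(s)\,e^{n(h+p)(s)}.
$$
This function is holomorphic for $-\varepsilon<\sigma<a$. On every closed substrip it is bounded by a multiple of $(1+|t|)^{1-2\beta n}$, and $2\beta n\ge12$. Hence
$$
W(y)=\frac1{2\pi i}\int_{\sigma-i\infty}^{\sigma+i\infty}H(s)e^{sy}\,ds
$$
is real and independent of $\sigma\in(-\varepsilon,a)$. For each such $\sigma$, the function $e^{-\sigma y}W(y)$ is bounded.

Taking $\sigma<0$ for $y>0$ and $\sigma>1$ for $y<0$ shows that $\int(1+e^{-y})|W|<\infty$. By Fourier inversion, $H$ is the transform of $W$ defined in Section 2.1. We check the three conditions of Definition 2.2.

*The values at $0$ and $1$.* By symmetry of $h+p$, we have $H(0)>0$ and
$$
\frac{H(1)}{H(0)}=\frac{A\varepsilon/4}{1+\varepsilon/4}>1 .
$$

*The sign of $F^*$.* Put $R^*(s)=R(1-s)=s+\varepsilon/4$. Inverting (1), and using the symmetry again, gives
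$$
F^*(u)=A\,I_{R^*}(u+\log A),\qquad F(u)=I_R(u-\log A).
$$
We have $R^*\ge\varepsilon/4$ on $(0,a)$. By Lemma 5.1, every real number is $n\psi'(\sigma)$ for some $\sigma$ in this interval. Lemma 5.2 therefore gives $F^*>0$ on all of $\mathbb R$.

*The sign of $F$.* Let $\sigma_0=1+\varepsilon/2$. Then $R\le-\varepsilon/4$ on $[\sigma_0,a)$. The same two lemmas give $F(u)<0$ for
$$
u\ge u_0:=n\psi'(\sigma_0)+\log A .
$$

It remains to estimate $u_0$. We have
$$
g'(\sigma_0)\le g'(1)+C\varepsilon,\qquad p'(\sigma_0)\le2\beta/\varepsilon=2\delta .
$$
The function $h$ is concave on the real axis. With $j$ and $J$ as in Lemma A.1(c),
$$
h'(\sigma_0)\le h'(1)=-(1-\delta)\int_\delta^{1/\delta}j(\tau)\,d\tau\le-J+3\delta .
$$
The last step uses $0\le j(\tau)\le e^{-\tau}$. Consequently,
$$
u_0\le n\big(g'(1)-J\big)+Cn\delta+\log(32/\delta^2)\le-\log B+Cn^{15/16}. \qquad\blacksquare
$$

### 5.4 Proof of Theorem 2.1

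For large $n$, combine Propositions 2.3 and 2.4. Only finitely many signatures remain. For each of them $\mathfrak m$ is finite by Minkowski's convex body theorem, so they are covered by increasing $C$. ∎

## 6. Proof of Theorem 2.5

Let $W$ be a test function with threshold $u_0$, and put
$$
M=\int_{-\infty}^{u_0}e^u|F(u)|\,du<\infty .
$$
We bound $H$ on the boundary of the strip in terms of $M$, and then use that bound to estimate $M$ itself.

### 6.1 Bounds on the boundary

Since $F^*\ge0$, formula (1) gives $H(0)\ge0$. Thus
$$
\int e^uF(u)\,du=G(1)H(1)>0 .
$$
As $F\le0$ beyond $u_0$, it follows that
$$
0<G(1)H(1)\le M,\qquad \int e^u|F(u)|\,du\le2M .
$$
Applying (1) on the line $\sigma=1$, we obtain
$$
|G(1+it)H(1+it)|\le2M,\qquad |G(1+it)H(-it)|\le G(1)H(0)\le M .
$$
The function $|G(1+it)|$ is even in $t$. Hence, on both lines $\sigma=0$ and $\sigma=1$,
$$
|H(s)|\le2M/|G(1+it)| . \tag{8}
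$$

### 6.2 Bounds in the strip

For $-1<\sigma<2$ define the holomorphic function
$$
h_0(s)=-\int_0^\infty\frac{\cosh\big((s-\frac12)\tau\big)-1}{\cosh(\tau/2)}\,e^{-\tau}\nu(\tau)\,d\tau .
$$
It satisfies
$$
\operatorname{Re}h_0(\sigma+it)-h_0(\sigma)=\int_0^\infty(1-\cos t\tau)\frac{\cosh\big((\sigma-\frac12)\tau\big)}{\cosh(\tau/2)}\,e^{-\tau}\nu(\tau)\,d\tau . \tag{9}
$$
For $0\le\sigma\le1$, this gives
$$
\operatorname{Re}h_0(s)\ge h_0(\sigma)\ge h_0(1)=h_0(0).
$$
On the two boundary lines, (9) and Lemma A.1(a) give
$$
\big|e^{n(h_0(s)-h_0(1))}\big|=G(1)/|G(1+it)| .
$$
Therefore $H(s)e^{-n(h_0(s)-h_0(1))}$ is bounded in the strip. By (8), its modulus on the boundary is at most $2M/G(1)$. The Phragmén–Lindelöf principle extends this bound to the interior. Writing $\psi_0=g+h_0$, we conclude that
$$
|G(s)H(s)|\le2M\,e^{n(\operatorname{Re}\psi_0(s)-\psi_0(1))},\qquad0<\sigma\le1 . \tag{10}
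$$

### 6.3 Conclusion

Take $\sigma=1-\eta$ with $\eta=\sqrt{(\log n)/n}$. For large $n$ we have $\eta\le\frac12$ and $n\eta\ge4$. By (9) and Lemma A.1(a), (b),
$$
\begin{aligned}
\operatorname{Re}\psi_0(\sigma+it)-\psi_0(\sigma)
&\le-\int_0^\infty(1-\cos t\tau)(e^{-\sigma\tau}-e^{-\tau})\nu(\tau)\,d\tau\\
&\le-\frac\eta2\int_0^\infty(1-\cos t\tau)e^{-\tau}\frac{d\tau}\tau
=-\frac\eta4\log(1+t^2).
\end{aligned}
$$
So (10) is integrable on this line. Inverting (1) gives
$$
|F(u)|\le M\,e^{-\sigma u}\,e^{n(\psi_0(\sigma)-\psi_0(1))}.
$$
Multiply by $e^u$, integrate up to $u_0$, and divide by $M>0$:
$$
1\le\eta^{-1}\exp\big(\eta u_0+n(\psi_0(1-\eta)-\psi_0(1))\big).
$$
By Lemma A.1(b), $|\psi_0''|\le C$ on $[\frac12,1]$. By Lemma A.1(c), $n\psi_0'(1)=n(g'(1)-J)=-\log B$. Taylor's theorem now gives
$$
u_0\ge-\log B-Cn\eta-\eta^{-1}\log(1/\eta)\ge-\log B-C\sqrt{n\log n}. \qquad\blacksquare
$$

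## 7. Discussion

### 7.1 Small degrees

Our result is asymptotic. The constant $C$ is effective, but neither it nor the exponent $15/16$ has been optimized. We claim no improvement of the tables of Zimmert (1981) or de la Maza (2002) in small degrees.

### 7.2 The true growth rate

Theorem 2.5 concerns the test functions of Definition 2.2. It does not say that any lattice attains the bound in Theorem 2.1, and the true exponential rate of $\mathfrak m(r_1,r_2)$ remains unknown.

Under the generalized Riemann hypothesis, discriminants satisfy bounds with the larger constants $215.3$ and $44.7$; see Odlyzko (1990). By Theorem 2.5, extending those constants to every ideal class would require information beyond the criterion of Proposition 2.3.

## Appendix A. The gamma factor

**Lemma A.1.**

(a) For $\sigma>0$,
$$
g(\sigma)-\operatorname{Re}g(\sigma+it)=\int_0^\infty(1-\cos t\tau)e^{-\sigma\tau}\nu(\tau)\,d\tau\ge\tfrac14\log(1+t^2/\sigma^2).
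$$

(b) We have $1/(2\tau)\le\tau\nu(\tau)\le1+1/\tau$. For $k\ge2$ and $\sigma>0$,
$$
g^{(k)}(s)=(-1)^k\int_0^\infty\tau^ke^{-s\tau}\nu(\tau)\,d\tau .
$$

(c) Let $j(\tau)=\tau\tanh(\tau/2)e^{-\tau}\nu(\tau)$ and $J=\int_0^\infty j(\tau)\,d\tau$. Then $0\le j(\tau)\le e^{-\tau}$ and
$$
n\big(g'(1)-J\big)=-\log B .
$$

*Proof.* (a) The product formula for $\Gamma$ gives
$$
n\big(g(\sigma)-\operatorname{Re}g(\sigma+it)\big)
=\frac{r_1}2\sum_{l\ge0}\log\Big(1+\frac{t^2}{(\sigma+2l)^2}\Big)+\frac{r_2}2\sum_{l\ge0}\log\Big(1+\frac{t^2}{(\sigma+l)^2}\Big).
$$
Apply the identity
$$
\tfrac12\log(1+t^2/b^2)=\int_0^\infty(1-\cos t\tau)e^{-b\tau}\frac{d\tau}\tau,\qquad b>0,
$$
and sum the geometric series. For the inequality, keep the terms with $l=0$ and use $r\ge n/2$.

(b) The bounds follow from $1/x\le(1-e^{-x})^{-1}\le1+1/x$. The product formula also gives
$$
ng''(s)=r_1\sum_{l\ge0}(s+2l)^{-2}+r_2\sum_{l\ge0}(s+l)^{-2}.
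$$
This is the stated integral for $k=2$. Differentiate for larger $k$.

(c) Direct simplification gives
$$
nj(\tau)=r_1\frac{e^{-\tau}}{(1+e^{-\tau})^2}+r_2\frac{e^{-\tau}}{1+e^{-\tau}} .
$$
Hence $j(\tau)\le e^{-\tau}$ and $nJ=r_1/2+r_2\log2$. Since $(\Gamma'/\Gamma)(1)=-\gamma$ and $(\Gamma'/\Gamma)(\frac12)=-\gamma-\log4$,
$$
ng'(1)=-\frac{r_1}2\log(4\pi e^\gamma)-r_2\log(2\pi e^\gamma).
$$
Subtracting $nJ$ proves the claim. ∎
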